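\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=2.8cm,vmargin=2.8cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\ep}{\varepsilon}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cC}{\mathcal C}
\newcommand{\fq}{\mathfrak q}

\begin{document}

\title[Segregated solutions along minimal surfaces]{Segregated solutions for a critical elliptic system concentrating along minimal surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study positive solutions of
$$-\Delta u=u^3+\beta uv^2,\qquad -\Delta v=v^3+\beta u^2v\qquad\hbox{in }\R^4.$$
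Let $\beta<0$ be arbitrary, and let $\Sigma$ be a closed, orientable, embedded minimal surface of $\Sp^3$ or $\Sp^4$ whose Jacobi fields all come from rotations. For every large $k$ we find a solution in which $u$ is close to one bubble, while $v$ is close to a sum of $k$ bubbles which, after stereographic projection, equidistribute on $\Sigma$. No symmetry of $\Sigma$ is needed, and every genus occurs. Conversely, if the peaks of solutions of this kind are distributed two-dimensionally at all scales, then they accumulate on a stationary rectifiable $2$-varifold.
\end{abstract}

\maketitle

\section{Introduction and main results}

The subject of this paper is the critical system
\begin{equation}\label{sys}
-\Delta u=u^3+\beta uv^2,\qquad -\Delta v=v^3+\beta u^2v\quad\hbox{in }\R^4,\qquad 0<u,v\in\mathcal D^{1,2}(\R^4).
\end{equation}
Cubic systems of this type describe binary Bose--Einstein condensates and incoherent optical beams. We take $\beta<0$, so that the two species repel each other.

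System \eqref{sys} has a conformally invariant analogue in each dimension $N\ge3$. When one component vanishes, it becomes the Yamabe equation
\begin{equation}\label{yam}
-\Delta u=|u|^{\frac4{N-2}}u\quad\hbox{in }\R^N,
\end{equation}
whose positive solutions are the {\em bubbles}. Sign-changing solutions of \eqref{yam} were first found by Ding \cite{D}. Del Pino, Musso, Pacard and Pistoia \cite{dPMPP,dPMPP2} built solutions with one positive bubble and many negative ones. Seen on $\Sp^N$, the negative bubbles accumulate on a great circle, on linked great circles or, if $N\ge5$, on a Clifford torus. Configurations with two nearby circles appear in \cite{MM}.

For the repulsive system, the counterparts of Ding's solutions are due to Clapp and Pistoia \cite{CP} and Clapp and Szulkin \cite{CS}. Chen, Medina and Pistoia \cite{CMP} solved \eqref{sys} for small $|\beta|$, with $u$ close to a bubble and $v$ close to $k$ bubbles at the vertices of a regular polygon. They also treated several components on linked great circles, and they asked about the regime in which $\beta$ is fixed and $k\to\infty$. Polygonal solutions are studied for $N=3$ in \cite{GLW,FMP}. For $N\ge5$ they were recently obtained by Ceresa Dussel, Medina and Pistoia \cite{CDMP} for small $|\beta|$, and by Gao, Guo and Zhang \cite{GGZ} for fixed $\beta$.

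In all these gluing constructions a symmetry group holds the peaks in place, and the limit set is a union of circles or a flat torus. These sets are minimal submanifolds of the sphere. One would like to know whether it is their symmetry or their minimality that makes them concentration sets. We show that, for surfaces and for system \eqref{sys}, it is minimality.

By stereographic projection, \eqref{sys} is equivalent to
\begin{equation}\label{sysS}
-\Delta u+2u=u^3+\beta uv^2,\qquad -\Delta v+2v=v^3+\beta u^2v\quad\hbox{on }\Sp^4\subset\R^5 .
\end{equation}
The unit sphere of $\R^4$ becomes the equator $\Sp^3$, and the bubble $U(x)=2\sqrt2/(1+|x|^2)$ becomes the constant $\sqrt2$. We look for solutions of the form
\begin{equation}\label{form}
u=\sqrt2+\phi,\quad v=\sum_{i=1}^kU_{\delta_i,\xi_i}+\psi,\qquad
U_{\delta,\xi}(x):=\frac{2\sqrt2\,\delta}{\delta^2+(1-\delta^2/4)|x-\xi|^2},
\end{equation}
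where the $U_{\delta,\xi}$, $\xi\in\Sp^4$, are the bubbles of the sphere. A sequence of configurations $\{\xi_1,\dots,\xi_k\}$ is called {\em two-dimensional} if, for some $C$ independent of $k$,
\begin{equation}\label{2D}
\min_{j\ne i}|\xi_j-\xi_i|\ge\frac{k^{-1/2}}C,\qquad \frac{kr^2}C\le\#\{j:|\xi_j-\xi_i|<r\}\le Ckr^2
\end{equation}
for all $i$ and all $r\in[k^{-1/2},1]$. A minimal surface $\Sigma\subset\Sp^n$ is {\em nondegenerate in} $\Sp^n$ if each of its Jacobi fields is the normal part of a Killing field of $\Sp^n$. We write $|\Sigma|$ for its area.

\begin{theorem}\label{thm1}
Let $\beta<0$ and $n\in\{3,4\}$. Let $\Sigma\subset\Sp^n$ be a closed, connected, orientable, embedded minimal surface, nondegenerate in $\Sp^n$. For every large $k$, system \eqref{sysS} has a smooth positive solution $(u_k,v_k)$ of the form \eqref{form}, with $\|\phi\|_{H^1}+\|\psi\|_{H^1}\le e^{-k}$ and with peaks satisfying \eqref{2D}. As $k\to\infty$, uniformly in $i,j$,
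$$\operatorname{dist}(\xi_i,\Sigma)\to0,\qquad \frac{\delta_i}{\delta_j}\to1,\qquad \log\frac1{\delta_i}=\frac{\pi}{|\beta|\,|\Sigma|}\,k\log k+\cO(k),$$
and
$$\frac1k\,v_k^4\,dx\rightharpoonup\frac{32\pi^2}{3|\Sigma|}\,\mathcal H^2|_\Sigma\quad\hbox{as measures on }\Sp^4.$$
\end{theorem}

The great sphere and the Clifford torus are nondegenerate in $\Sp^3$, since their Jacobi operators $\Delta+2$ and $\Delta+4$ have nullity $3$ and $4$. Kapouleas and Wiygul \cite{KW} proved that Lawson's surface $\xi_{g,1}$ is nondegenerate in $\Sp^3$ for each $g\ge2$. Thus, {\em for every $\beta<0$ and every $g\ge0$, there are solutions of \eqref{sys} concentrating along a surface of genus $g$ in $\R^4$.}

Our second result shows that minimality is necessary. It assumes no regularity of the limit set.

\begin{theorem}\label{thm2}
Let $\beta<0$. Consider solutions of \eqref{sysS} of the form \eqref{form}, with $k\to\infty$. Assume \eqref{2D} and
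$$\delta_i\le C\delta_j,\qquad \delta_i+\|\phi\|_{H^1}+\|\psi\|_{H^1}\le e^{-k/C}\qquad\hbox{for all }i,j.$$
Then every Hausdorff limit $S$ of the sets $\{\xi_1,\dots,\xi_k\}$ is the support of a stationary rectifiable $2$-varifold in $\Sp^4$ with density bounded below. In particular, an open dense subset of $S$ is a smooth minimal surface.
\end{theorem}

Let us describe the method. A Lyapunov--Schmidt reduction turns \eqref{sysS} into the search for equilibria of $k$ repelling charges, with a kernel that behaves like $|x-x'|^{-2}$. The integral of this kernel over a surface diverges logarithmically. Charges spread evenly on $\Sigma$ therefore have energy about $\pi k^2\log k/|\Sigma|$, which is stationary when the area is. The difficulty is that the microscopic arrangement of the charges is unknown, so there is no approximate equilibrium to perturb. We instead maximize over the charges and over Lipschitz graphs of small slope, and then minimize over the positions on $\Sigma$. The optimal points turn out to be equidistributed at every scale larger than their spacing. A discrete regularity theorem then shows that the slope constraint is not active.

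\begin{remark}\rm
Several ingredients have precedents. The balance which makes $\delta_i$ exponentially small is that of \cite{CMP}; see also V\'etois and Wang \cite{VW} for a scalar equation with many peaks. Optimizing the positions of many peaks or necks is an idea used in \cite{AW,ChS}, and moving one point of an optimal configuration is classical for Riesz energies \cite{HS}. The penalization of the unstable modes is in the spirit of White \cite{W}. Proposition \ref{comp} is a discrete relative of the compactness theorem in \cite{BBM}. Proposition \ref{slope} follows the pattern of Allard's theorem \cite{Al}, and Section \ref{sec4} takes its view of stress tensors from Ambrosio and Soner \cite{AS}. Concentration on minimal submanifolds is known for supercritical problems \cite{dPMM}, where the solution is a smooth tube rather than a cloud of bubbles.
\end{remark}

\begin{remark}\rm
If the first component is deleted from Section \ref{sec2}, the same proofs give both theorems for $-\Delta v+\lambda v=v^3$ on $\Sp^4$, where $\lambda=2+2|\beta|$. We do not treat degenerate or non-orientable surfaces, more than two components, or sign-changing solutions of \eqref{yam}.
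\end{remark}

Section \ref{sec2} contains the reduction. The finite-dimensional problem is solved in Section \ref{sec3}, which ends with the proof of Theorem \ref{thm1}. Theorem \ref{thm2} is proved in Section \ref{sec4}. Throughout, $k$ is large and $c,C$ are positive constants independent of $k$. Distances and balls $B_r(x)$ are those of $\R^5$.

\section{The reduction to a Coulomb energy}\label{sec2}

\subsection{Setting of the problem}
Put $b:=-\beta$, $\cP:=-\Delta+2$ and $\cP_b:=\cP+2b$. We equip $H^1(\Sp^4)$ with the scalar product $\langle f,g\rangle=\int f\cP_bg$ and its norm $\|\cdot\|$. We write $|\cdot|_p$ for the $L^p$ norm. The solutions of \eqref{sysS} are the critical points of
$$J(u,v):=\int_{\Sp^4}\frac12(u\cP u+v\cP v)-\frac14(u^4+v^4)+\frac b2u^2v^2 .$$

Let $K/4\pi^2$ be the Green function of $\cP_b$, and write $K(x,x')=\mathsf k(|x-x'|^2)$. The radial equation shows that $\mathsf k$ is smooth on $(0,4]$, with $\mathsf k>0>\mathsf k'$. Near $0$ it gives $\mathsf k(\tau)=\tau^{-1}+a_1(\tau)\log\tau+a_2(\tau)$, with $a_1,a_2$ analytic. In particular,
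\begin{equation}\label{green}
|\partial_\tau^j(\mathsf k(\tau)-\tau^{-1})|\le C_j\tau^{-1/2-j}.
\end{equation}

Fix a large constant $C_0$. Parameters $(\delta_i,\xi_i)_{i\le k}$ are {\em admissible} if
$$\delta:=\max\delta_i<e^{-k/C_0},\qquad \delta<C_0\min\delta_i,\qquad|\xi_i-\xi_j|>k^{-2}\quad(i\neq j).$$
The symbol $\cO^*(\delta^a)$ denotes a quantity bounded by $|\log\delta|^C\delta^a$. It absorbs powers of $k$. Set
$$U_i:=U_{\delta_i,\xi_i},\qquad V_i:=\cP_b^{-1}U_i^3>0,\qquad V:=\sum V_i,\qquad \vartheta:=k^{-2}/8.$$
Since $\cP U_i=U_i^3$, the explicit form of $U_i$ gives $U_i\ge c\delta$ and
\begin{equation}\label{basic}
\begin{gathered}
0\le U_i-V_i=2b\,\cP_b^{-1}U_i=\cO^*(\delta),\qquad U_i=\cO^*(\delta)\ \hbox{ outside }B_\vartheta(\xi_i),\\
|U_i|_2+|U_i^2|_{4/3}=\cO^*(\delta).
\end{gathered}
\end{equation}
Thus $V=U_i+\cO^*(\delta)$ in $B_\vartheta(\xi_i)$, and $V=\cO^*(\delta)$ outside these balls. Consequently
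\begin{equation}\label{powers}
\Big|V^2-\sum U_i^2\Big|\le\cO^*(\delta)\sum U_i,\qquad \Big|V^3-\sum U_i^3\Big|\le\cO^*(\delta)\sum U_i^2 .
\end{equation}

Let $D_{i0}:=\delta_i\partial_{\delta_i}$, let $D_{i1},\dots,D_{i4}$ be the components of $\delta_i\partial_{\xi_i}$ in an orthonormal frame, and put $Z_{il}:=D_{il}V_i$. Such derivatives of $U_i$, of any fixed order, are bounded by $CU_i$. The six functions $U_i,D_{il}U_i$ are orthogonal in $L^2(U_i^2dx)$. By \eqref{basic}, the Gram matrix of all the $V_i,Z_{il}$ is therefore diagonal up to $\cO^*(\delta)$, with diagonal entries in $[c,C]$. The corrections will belong to
$$\mathcal X:=\Big\{(\phi,\psi)\in H^1\times H^1:\ \int x\,\phi\,dx=0,\ \ \langle\psi,Z_{il}\rangle=0\ \hbox{ for all }i,l\Big\}.$$

\subsection{The invertibility of the linear operator}
Let $\mathcal L$ be the operator on $\mathcal X$ which represents $J''(\sqrt2,V)$.

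\begin{proposition}\label{lin}
For admissible parameters, $\mathcal L$ is invertible and $\|\mathcal L^{-1}\|\le C$.
\end{proposition}

\begin{proof}
The quadratic form of $\mathcal L$ is
$$\int\phi(\cP-6+bV^2)\phi+\Big(\|\psi\|^2-3\int V^2\psi^2\Big)+4\sqrt2\,b\int V\phi\psi .$$
The last term is $\cO^*(\delta)\|\phi\|\|\psi\|$. For each of the other two it suffices to find an orthogonal splitting $H_+\oplus H_-$ on which the form is uniformly positive and uniformly negative, respectively. Indeed, one then tests $f_++f_-$ against $f_+-f_-$.

For $\phi$, let $H_-$ be the constants and let $H_+$ be spanned by the spherical harmonics of degree at least two, on which $\cP\ge12$.

For $\psi$, let $H_+$ be the orthogonal complement of all the $V_i,Z_{il}$. The elements of $H_-$ are then of the form $\sum c_iV_i+\cO^*(\delta)|c|$, and on them the form equals $-(2\int U_1^4+\cO^*(\delta))|c|^2$. Let now $\psi\in H_+$. Take logarithmic cut-offs $\eta_i$, equal to $1$ in $B_{\delta^{1/2}}(\xi_i)$ and supported in $B_{\delta^{1/4}}(\xi_i)$. Their supports are disjoint, and $\sum\int|\nabla\eta_i|^4\le Ck|\log\delta|^{-3}\to0$. By conformal invariance, the problem $\cP f=\lambda U_i^2f$ has eigenvalues $1,3,6,\dots$, and $U_i,D_{il}U_i$ span its first two eigenspaces. The projection of $\eta_i\psi$ on these is $\cO(\delta)\|\psi\|$. Since $|V^2-\sum\eta_i^2U_i^2|_2=\cO^*(\delta)$, we obtain
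$$3\int V^2\psi^2\le\frac12\sum\int\eta_i\psi\,\cP(\eta_i\psi)+o(1)\|\psi\|^2\le\Big(\frac12+o(1)\Big)\|\psi\|^2,$$
as required.
\end{proof}

\subsection{The size of the error term}
We have $J'(\sqrt2,V)=(\sqrt2\,bV^2,\sum U_i^3-V^3)$. By \eqref{basic} and \eqref{powers},
\begin{equation}\label{err}
|V^2|_{4/3}=\cO^*(\delta),\qquad\Big|\sum U_i^3-V^3\Big|_{4/3}=\cO^*(\delta^2).
\end{equation}

\begin{proposition}\label{corr}
For admissible parameters there is a unique $(\phi,\psi)\in\mathcal X$ of norm at most $k^{-2}$ such that $J'(\sqrt2+\phi,V+\psi)$ vanishes on $\mathcal X$. It depends smoothly on the parameters, and its norm is $\cO^*(\delta)$. At a critical point of
$$\tilde J(\delta_1,\dots,\delta_k,\xi):=J(\sqrt2+\phi,V+\psi),$$
the pair $(u,v)=(\sqrt2+\phi,V+\psi)$ is a smooth positive solution of \eqref{sysS}.
\end{proposition}

\begin{proof}
Near $(\sqrt2,V)$ we have $\|J'''\|\le Ck$. The first two assertions thus follow from Proposition \ref{lin}, \eqref{err} and the contraction principle.

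Write $J'(u,v)=(h,\sum c_{il}\cP_bZ_{il})$, with $h(x)=\lambda\cdot x$ and $\lambda\in\R^5$. Differentiating the relations which define $\mathcal X$, we find at a critical point
$$0=D_{jl'}\tilde J=\sum c_{il}\big(\langle Z_{il},Z_{jl'}\rangle-\langle D_{jl'}Z_{il},\psi\rangle\big).$$
The matrix is diagonal up to $\cO^*(\delta)$, so all $c_{il}$ vanish. Standard regularity for critical growth shows that $u,v$ are smooth. The invariance of $J$ under the conformal flow of $\nabla h$ now gives
$$0=\int h(\nabla h\cdot\nabla u-hu)=-\sqrt2\int h^2+o(|\lambda|^2),$$
whence $\lambda=0$. Finally, since $b>0$, the negative part $u^-$ satisfies $\int u^-\cP u^-\le|u^-|_4^4$. As $u^-\le|\phi|$ is small in $L^4$, it vanishes. The same applies to $v$, and the strong maximum principle gives positivity.
\end{proof}

\subsection{The reduced problem}

\begin{proposition}\label{exp}
There is a constant $c_b$, depending only on $b$, such that
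$$\tilde J=\frac{8\pi^2}3(k+1)+16\pi^2\Big[b\sum_i\delta_i^2\Big(\log\frac1{\delta_i}+c_b\Big)-\sum_{i\ne j}\delta_i\delta_jK(\xi_i,\xi_j)\Big]+\cO^*(\delta^{5/2}),$$
in the $C^2$ sense with respect to the variables $(\log\delta_i,\xi_i)$.
\end{proposition}

\begin{proof}
In this proof ``const'' stands for numbers depending only on $b$.

\noindent\textbf{Step 1.} Put $h_i:=V-U_i$. By \eqref{basic},
$$\|V\|^2=\sum\int (U_i^4+U_i^3h_i),\qquad\int V^4=\sum\int(U_i^4+4U_i^3h_i)+\cO^*(\delta^4).$$
Since $\int U_i^4=32\pi^2/3$, it follows that $J(\sqrt2,V)=\frac{8\pi^2}3(k+1)-\frac12\sum\int U_i^3h_i+\cO^*(\delta^4)$. We have $\int U_i^3=8\sqrt2\pi^2\delta_i+\cO^*(\delta^3)$ and $\int|x-\xi_i|U_i^3=\cO(\delta^2)$. Hence, for $j\ne i$,
$$\int U_i^3V_j=32\pi^2\delta_i\delta_jK(\xi_i,\xi_j)+\cO^*(\delta^3).$$
Next, $U_i/\delta_i=2\sqrt2|x-\xi_i|^{-2}+\cO(\delta)$ in $L^{4/3}$. Integrating $U_i^2$ explicitly, we get
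$$\int U_i^3(U_i-V_i)=2b\int U_i^2-4b^2\int U_i\cP_b^{-1}U_i=32\pi^2b\,\delta_i^2\Big(\log\frac1{\delta_i}+{\rm const}\Big)+\cO^*(\delta^3).$$

\noindent\textbf{Step 2.} Let $\mathcal E\in\mathcal X$ represent $J'(\sqrt2,V)$. Then $\tilde J=J(\sqrt2,V)-\frac12\langle\mathcal E,\mathcal L^{-1}\mathcal E\rangle+\cO^*(\delta^3)$. Put $\chi_i:=(\cP+bU_i^2)^{-1}U_i^2$ and $\chi:=\sum\chi_i$. The maximum principle gives $0<\chi_i\le\cP^{-1}U_i^2\le\cO^*(\delta)U_i$. By \eqref{basic} and \eqref{powers},
$$|V^2-U_i^2|\chi_i\le\cO^*(\delta^2)\sum U_j^2,\qquad|\chi|_{4/3}+|V\chi|_{4/3}=\cO^*(\delta^2).$$
So $J''(\sqrt2,V)(\chi,0)=(V^2,0)+\cO^*(\delta^2)$ in $L^{4/3}$, and $(\chi,0)$ is within $\cO^*(\delta^2)$ of $\mathcal X$. By \eqref{err}, $\mathcal L^{-1}\mathcal E=\sqrt2\,b(\chi,0)+\cO^*(\delta^2)$, and
$$\tfrac12\langle\mathcal E,\mathcal L^{-1}\mathcal E\rangle=b^2\sum\int U_i^2\chi_i+\cO^*(\delta^3).$$
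Use the stereographic coordinates in which $U_i$ becomes $U$. Their conformal factor is $\omega=\delta_i/(1+\delta_i^2|y|^2/4)$, and $\omega U^2=\delta_iU^2+\cO(\delta^2)$ in $L^{4/3}(\R^4)$. Therefore
$$\int U_i^2\chi_i=\int_{\R^4}\omega U^2(-\Delta+bU^2)^{-1}(\omega U^2)={\rm const}\cdot\delta_i^2+\cO(\delta^3).$$
This proves the expansion in $C^0$, with remainder $\cO^*(\delta^3)$.

\noindent\textbf{Step 3.} We claim that the derivatives of $\tilde J$ of any order $j$ are bounded by $k^{C_j}$. Fix admissible parameters $(\delta_i^0,\xi_i^0)$ and let $(\log\delta_i,\xi_i)$ vary by at most $k^{-3}$. All previous estimates remain valid. Write $\xi_i=e^{\Omega_i}\xi_i^0$, where $\Omega_i$ generates the rotation in the plane of $\xi_i^0$ and $\xi_i$. Multiplying $\Omega_i$ by a cut-off, we obtain a diffeomorphism $\Theta$, $C^1$-close to the identity, which equals $e^{\Omega_i}$ in $B_\vartheta(\xi_i^0)$ and the identity outside the balls $B_{2\vartheta}(\xi_i^0)$. Transport the frames by $e^{\Omega_i}$ and pull everything back by $\Theta$.

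The derivatives of the new metric with respect to the parameters are bounded by powers of $k$. So are those of $U_i\circ\Theta$ and $(D_{il}U_i)\circ\Theta$ in $L^4$, because these functions are independent of $\xi$ in $B_\vartheta(\xi_i^0)$ and smooth at scale $\vartheta$ elsewhere. The same then holds for $V_i\circ\Theta$ in $H^1$ and for the linear forms defining $\mathcal X$. The correction and its multipliers solve a polynomial equation with these coefficients. By Proposition \ref{lin}, the inverse of its linearization is bounded by a power of $k$. Differentiating the equation proves the claim.

The explicit terms of the expansion obey the same bounds. Thus, along any line, the remainder is $\cO^*(\delta^3)$ and its twelfth derivative is at most $k^C$. Interpolation on intervals of length $\delta^{1/4}$ bounds its first two derivatives by $\cO^*(\delta^{5/2})$.
\end{proof}

We now eliminate the common scale of the bubbles. Given $\Sigma$, set
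$$\ep:=(|\Sigma|/k)^{1/2},\qquad\ell:=\log(1/\ep),\qquad\kappa:=\ell^{-3/4}.$$
Let $\mathcal D$ be the set of $(p,\xi)\in\R^k\times(\Sp^4)^k$ with $\sum p_i=k$, $|p_i-1|<2\kappa$ and $|\xi_i-\xi_j|>k^{-2}$. We always write $q_i:=\sqrt{p_i}$.

\begin{proposition}\label{red}
There is a smooth $O(5)$-invariant function on $\mathcal D$,
$$F(p,\xi)=\ep^4\sum_{i\ne j}q_iq_jK(\xi_i,\xi_j)+R(p,\xi),\qquad\|R\|_{C^2}=o(\ep^2),$$
each of whose critical points gives a positive solution of the form \eqref{form}. The remainders are $\cO^*(\delta)$, the ratio $\delta_i/q_i$ is independent of $i$, and $\log(1/\delta_i)=F/(bk\ep^4)+\cO(1)$.
\end{proposition}

Here derivatives are measured in Euclidean operator norms.

\begin{proof}
Let $M:=(bk)^{-1}\big[\sum_{i\ne j}q_iq_jK(\xi_i,\xi_j)+\frac b2\sum p_i\log p_i\big]-c_b$. Then $M\ge ck$ and $\|M\|_{C^2}\le k^C$. Substitute $\delta_i=q_ie^{-M-\sigma}$, with $\sigma\in[\frac14,\frac34]$, in Proposition \ref{exp}. This gives
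$$\tilde J=\tfrac{8\pi^2}3(k+1)+16\pi^2bk\,e^{-2M}\big(\sigma e^{-2\sigma}+\cO(e^{-ck})\big),$$
where the error is measured in $C^2$. The last factor has a unique, nondegenerate maximum in $\sigma$. Its value is $e^{-2\tilde R}/2e$, with $\|\tilde R\|_{C^2}\le Ce^{-ck}$. Take $F:=bk\ep^4(M+c_b+\tilde R)$. The term $\ep^4\sum p_i\log p_i$ is $o(\ep^2)$ in $C^2(\mathcal D)$. We conclude by Proposition \ref{corr}, since $\|U_i-V_i\|=\cO^*(\delta)$.
\end{proof}

\section{Equilibria near a minimal surface}\label{sec3}

\subsection{Setting of the minimax problem}
Let $\Sigma$ be as in Theorem \ref{thm1}. Its normal bundle in $\Sp^n$ is trivial: for $n=4$ its Euler number is the self-intersection number of $\Sigma$, which is zero. Choose an orthonormal normal frame, viewed as a linear map $\nu(z):\R^{n-2}\to\R^5$, and use the tubular coordinates
$$X(z,y):=\sqrt{1-|y|^2}\,z+\nu(z)y,\qquad z\in\Sigma,\quad y\in\R^{n-2}.$$
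Let $A$ be the second fundamental form, with values in $\R^{n-2}$. The second variation of area is
$$Q(Y):=\int_\Sigma|\nabla^\perp(\nu Y)|^2-|Y\cdot A|^2-2|Y|^2,\qquad Y:\Sigma\to\R^{n-2}.$$

For two points $(z,y)$, $(z',y')$ put $d:=|z'-z|$, $e:=(z'-z)/d$ and $s:=(y'-y)/d$. Tensors at $z$ will be evaluated on the projection of $e$ to $T_z\Sigma$. The quotient $(X(z',y')-X(z,y))/d$ equals $e$ when $y=s=0$. In general it equals
$$\sqrt{1-|y|^2}\,e+(\partial_e\nu)y+\nu s-\frac{y\cdot s}{\sqrt{1-|y|^2}}\,z+\cO(d),$$
and this may be differentiated in $(y,s)$. By \eqref{green},
$$K(X(z,y),X(z',y'))=d^{-2}H(y,s),$$
where $H$ is smooth near the origin, uniformly in $z,z'$. Up to errors $\cO(d)$ in the coefficients, the second-order Taylor polynomial of $H$ is
\begin{equation}\label{H}
1+2y\cdot A(e,e)-\fq(y,s),\qquad \fq:=|\nu s+(\partial_e\nu)y|^2-|y|^2-4\big(y\cdot A(e,e)\big)^2 .
\end{equation}
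Let $S\Sigma$ be the unit tangent bundle, whose fibres have length $2\pi$. Since $A$ is trace-free,
\begin{equation}\label{avg}
\int_{S_z\Sigma}A(e,e)\,de=0,\qquad\int_{S\Sigma}\fq(Y,\partial_eY)=\pi Q(Y).
\end{equation}

Let $\omega_h$ be $L^2$-orthonormal eigenfields of $Q$ corresponding to all its eigenvalues $\lambda_h\le0$, and fix $\Lambda>\max|\lambda_h|$. Put $\Pi_hY:=\int\omega_h\cdot Y$. The form $Q+\Lambda|\Pi\cdot|^2$ is positive definite. For $\alpha=(\alpha_h)$, the unique minimizer of $Q(Y)+\Lambda|\Pi Y-\alpha|^2$ is
$$Y_\alpha:=\sum_h\frac{\Lambda\alpha_h}{\Lambda+\lambda_h}\,\omega_h .$$
Fix $a_0>0$ so that $|Y_\alpha|\le1$ and $Y_\alpha$ is $1$-Lipschitz whenever $|\alpha|\le a_0$.

For $z\in\Sigma^k$ and $y\in(\R^{n-2})^k$, write $d_{ij}:=|z_i-z_j|$ and define
\begin{gather*}
\Pi_h(z,y):=\ep^2\sum_i\omega_h(z_i)\cdot y_i,\\
\cG(z,a;p,y):=F\big(p,(X(z_i,y_i))_i\big)-\pi\Lambda\ell\,|\Pi(z,y)-a|^2,\\
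\cC(z):=\Big\{(p,y):\ \sum p_i=k,\ \ |p_i-1|\le\kappa,\ \ |y_i|\le\kappa,\ \ |y_i-y_j|\le\kappa d_{ij}\Big\},\\
W(z,a):=\max_{\cC(z)}\cG(z,a;\cdot).
\end{gather*}
The compact convex set $\cC(z)$ depends continuously on $z$. Hence $W$ attains its minimum under the conditions
$$d_{ij}\ge2k^{-2},\qquad|a|\le a_0\kappa,\qquad a_h=0\ \hbox{ if }\lambda_h=0.$$
From now on $(z,a)$ is a minimizer and $(p,y)$ is a corresponding maximizer. We will show that $p$ and the points $\xi_i:=X(z_i,y_i)$ form a critical point of $F$.

The main comparison consists in moving one point. Fix $i$ and $x\in\Sigma$, with $|x-z_j|\ge2k^{-2}$ for $j\ne i$. Let $z'$ be obtained from $z$ by replacing $z_i$ with $x$, and let $(p',y')$ be a maximizer for $(z',a)$. By Kirszbraun's theorem, $y'_j=\hat y(z'_j)$ for a $\kappa$-Lipschitz map $\hat y$ on $\Sigma$ with $|\hat y|\le\kappa$. Put $\hat X(\zeta):=X(\zeta,\hat y(\zeta))$ and
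$$P(\zeta):=\ep^2\sum_{j\ne i}q_j'K(\hat X(\zeta),\hat X(z_j)).$$
The map $\hat X$ changes distances by a factor $1+\cO(\kappa)$. We have $(p',\hat y(z))\in\cC(z)$ and $W(z,a)\le W(z',a)$. Moving one point changes the penalty by $\cO(\ell\kappa^2\ep^2)=o(\ep^2)$. Therefore
\begin{equation}\label{move}
0\le\ep^{-2}\big(W(z,a)-\cG(z,a;p',\hat y(z))\big)\le2q_i'\big(P(x)-P(z_i)\big)+o(1).
\end{equation}

\subsection{The distribution of the points}

\begin{proposition}\label{sep}
There is $c_1>0$ such that $d_{ij}\ge c_1\ep$ for all $i\ne j$.
\end{proposition}

\begin{proof}
Fix $i$, let $\mu_i:=\ep^2\sum_{j\ne i}\delta_{z_j}$, and centre all balls at $z_i$. For $r=\ep e^t$ put
$$D(t):=\int_{B_r}\big(|\zeta-z_i|^{-2}-r^{-2}\big)d\mu_i,\qquad T(t):=r\int_{\Sigma\setminus B_r}|\zeta-z_i|^{-3}d\mu_i .$$
Then $D'(t)=2\mu_i(B_r)/r^2$ and $T(t)\le C\int_t^\infty e^{t-t'}D'(t')dt'$. For small $c$, the points at distance at least $c\ep$ from every $z_j$ cover half of $\Sigma$. Averaging \eqref{move} over them gives $\int|\zeta-z_i|^{-2}d\mu_i\le C\ell$. So $D(t)\le C_1t$ for $t\ge\ell/2$, with $C_1\ge1$.

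Let $t_0\ge2C_1$ be a large constant, let $t_0\le t\le\ell/2$, and note that $\kappa+r\le Ct^{-1/2}$. Apply \eqref{move} with $x\in B_r$. The points outside $B_{2r}$ contribute at most $CT(t)$ to $P(x)-P(z_i)$. Hence
\begin{equation}\label{loc}
D(t)\le(1+Ct^{-1/2})\int_{B_{2r}}|x-\zeta|^{-2}d\mu_i(\zeta)+CT(t)+1 .
\end{equation}
Suppose that $D'(t)\le t$. Let $\Omega$ be the set of points of $\Sigma\cap B_{(1-t^{-1/2})r}$ at distance at least $\ep/t$ from all $z_j$, $j\ne i$. The area removed is at most $C\mu_i(B_r)/t^2$, so $|\Omega|\ge\pi r^2(1-Ct^{-1/2})$. The integral $\int_\Omega|x-\zeta|^{-2}dx$ is at most $2\pi(t+\log t+C)$ for $\zeta\in B_r$, and at most $C\log t$ for $\zeta\in B_{2r}\setminus B_r$. Averaging \eqref{loc} over $\Omega$ yields
\begin{equation}\label{ode}
D-tD'\le Ct^{1/2}(D'+T+1).
\end{equation}
If instead $D'(t)>t$, then \eqref{ode} is trivial as long as $D(t)\le2C_1t$.

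Assume that $D(t)\le2C_1t$ for all $t\ge t_*$, where $t_*\in[t_0,\ell/2]$. Divide \eqref{ode} by $t^2$ and integrate over $[t_*,\ell/2]$. Fubini's theorem for $T$ and an integration by parts give
$$\frac{D(t_*)}{t_*}\le C_1+C\int_{t_*}^\infty t^{-3/2}(D'+1)\,dt\le C_1+CC_1t_*^{-1/2}\le\frac32C_1 .$$
By continuity, $D(t_0)\le2C_1t_0$. This bounds $\ep^2d_{ij}^{-2}$ for every $j$.
\end{proof}

Define
$$\mu:=\ep^2\sum_j\delta_{z_j},\qquad\Phi(x):=\int\max(|x-\zeta|,\ep)^{-2}d\mu(\zeta),\qquad E:=1+\max_i\Phi(z_i)-\min_\Sigma\Phi .$$
By Proposition \ref{sep}, $\mu(B_r(x))\le Cr^2$ for $r\ge\ep$. Hence $\Phi\le C\ell$ and $|\nabla\Phi|\le C/\ep$. Call $x\in\Sigma$ {\em free} if $|x-z_j|\ge c_1\ep/2$ for all $j$. Every point of $\Sigma$ is within $C\ep$ of a free point. At a free point, and at $z_i$, we have $P=\Phi+\cO(\kappa\ell)$. So \eqref{move} gives
\begin{equation}\label{E1}
E\le C\ell^{1/4}.
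\end{equation}
This will later be improved to $E\le C$.

\begin{proposition}\label{equi}
We have $|\Phi-2\pi\ell|\le CE$ on $\Sigma$. Moreover, let $x\in\Sigma$ and $r=\ep e^t$ with $3\le t\le\ell$. Then
\begin{equation}\label{balls}
\mu(B_r(x))=\pi r^2\big(1+\cO(Et^{-1}\log t)\big)\qquad\hbox{if }r\le1/\ell,
\end{equation}
and, for every Lipschitz function $g$ on $\Sp^4$,
\begin{equation}\label{dirs}
\int_{\ep\le|\zeta-x|<r}g\Big(\frac{\zeta-x}{|\zeta-x|}\Big)\frac{d\mu(\zeta)}{|\zeta-x|^2}=t\int_{S_x\Sigma}g\,de+\cO\big(\|g\|_{C^{0,1}}E\log^2t\big).
\end{equation}
\end{proposition}

\begin{proof}
The mean of $\Phi$ over $\Sigma$ is $2\pi\ell+\cO(1)$. For $x,\zeta\in\Sigma$ we have $\Delta_\Sigma|x-\zeta|^{-2}\ge|x-\zeta|^{-4}-C$. So $\Delta_\Sigma\Phi\ge\Phi^2/|\Sigma|-C$ at distance greater than $\ep$ from the $z_j$. The maximum of $\Phi$ is therefore attained within $\ep$ of some $z_j$. Thus the oscillation of $\Phi$ is at most $E+C$, which proves the first assertion.

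Let $r\le1/\ell$. For $\zeta\in\Sigma$, the mean of $\max(|\cdot-\zeta|,\ep)^{-2}$ over $\Sigma\cap B_r(x)$ equals
$$\max(|x-\zeta|,r)^{-2}+2tr^{-2}\mathbf 1_{B_r(x)}(\zeta),$$
up to an error bounded by
$$\frac C{r^2}\log\frac{4r}{\ep+\big||x-\zeta|-r\big|}\quad\hbox{in }B_{2r}(x),\qquad\frac{Cr}{|x-\zeta|^3}\quad\hbox{elsewhere}.$$
By Proposition \ref{sep}, the $\mu$-integral of this error is bounded. Now set
$$D(t):=2\pi\ell-\int\max(|x-\zeta|,r)^{-2}d\mu,\qquad\hbox{so that}\quad D'(t)=2\mu(B_r(x))/r^2.$$
The mean of $\Phi$ over $\Sigma\cap B_r(x)$ is $2\pi\ell-D+tD'+\cO(1)$, so $|tD'-D|\le CE$. At $t=\ell-\log\ell$ we have $D/t=2\pi+\cO(\ell^{-1}\log\ell)$. Integrating $|(D/t)'|\le CE/t^2$ shows that $D/t$, and hence $D'$, equals $2\pi+\cO(Et^{-1}\log t)$. This is \eqref{balls}.

For \eqref{dirs}, use a smooth dyadic partition in $|\zeta-x|$. The first and last few pieces are bounded. A piece at scale $\rho=\ep e^\tau$ has size $\cO(\rho^{-2})$ and gradient $\cO(\rho^{-3})$. Average it over balls of radius $\ep e^{\tau/2}$ and apply \eqref{balls}. Its integrals with respect to $\mu$ and to area then differ by $\cO(E\tau^{-1}\log\tau)$. Summing over the pieces gives \eqref{dirs}.
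\end{proof}

Minimality enters through the following consequence of \eqref{avg} and \eqref{dirs}:
\begin{equation}\label{f}
f(x):=\int_{|\zeta-x|\ge\ep}\frac{A_x(\zeta-x,\zeta-x)}{|\zeta-x|^4}\,d\mu(\zeta)=\cO(E\log^2\ell).
\end{equation}

\subsection{The continuum limit}
We need to pass to the limit both on $\Sigma$ and at small scales. Let either $r=1$ or $r=r_k\to0$, and assume
$$t:=\log(r/\ep)\to\infty,\qquad E\le Ct^{1/4}.$$
If $r\to0$, rescale by $\zeta\mapsto(\zeta-x_k)/r$, with $x_k\in\Sigma$, and divide $\mu$ by $r^2$. We keep the same names for the rescaled objects. Along a subsequence the surfaces converge to a limit $\Sigma_\infty$, which is $\Sigma$ or a plane. On pairs of points, at distance $d$ and with direction $e$, consider the measure
$$\gamma:=t^{-1}d^{-2}\,\mathbf 1_{\{0<d<3\}}\,\mu\otimes\mu .$$
Its marginals are at most $C\mu$. The pairs with $d_1<d<d_2$ contribute at most $Ct^{-1}(1+\log(d_2/d_1))\mu$ to them. By Proposition \ref{equi}, $\int g(\zeta,e)\,d\gamma\to\int_{S\Sigma_\infty}g$ for $g\in C_c$, where $\zeta$ is the first point of the pair.

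\begin{proposition}\label{comp}
Let $Y=Y_k$ be defined on the support of $\mu$, and let $s$ be its difference quotient. Assume that $\int|Y|^2d\mu$ and $\int|s|^2d\gamma$ stay bounded on bounded sets. Then there is $Y_\infty\in H^1_{loc}(\Sigma_\infty)$ such that, along a subsequence,
$$\int\chi|Y-\varphi|^2d\mu\to\int_{\Sigma_\infty}\chi|Y_\infty-\varphi|^2,\qquad\int g(\zeta,e)\cdot s\,d\gamma\to\int_{S\Sigma_\infty}g\cdot\partial_eY_\infty$$
for all continuous $\varphi$ and all $\chi,g\in C_c$.
\end{proposition}

\begin{proof}
By a diagonal argument we may work in a bounded set. For $e^{\sqrt t-t}\le\rho\le e^{-t/3}$ define
$$\pi_\rho(dx,d\zeta):=\mu(B_\rho(x))^{-1}\mathbf 1_{\{|x-\zeta|<\rho\}}\,dx\,d\mu(\zeta).$$
By \eqref{balls}, its marginals are the area and $(1+o(1))\mu$.

\noindent\textbf{Step 1.} Since $\int_{d/2}^\infty\rho^{-5}d\rho=4d^{-4}$, there is $\rho\in[e^{-2t/3},e^{-t/3}]$ such that
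$$\iint_{d<2\rho}|Y(\zeta)-Y(\zeta')|^2\,d\mu\,d\mu\le C\rho^4 .$$
Let $\hat Y(x)$ be the $\mu$-mean of $Y$ with a smooth radial weight supported in $B_\rho(x)$. Jensen's inequality gives $\int|\nabla\hat Y|^2\le C$ and $\int|\hat Y(x)-Y(\zeta)|^2d\pi_\rho\le C\rho^2$. Rellich's theorem yields $Y_\infty$ and the first limit.

\noindent\textbf{Step 2.} We may assume that $g$ is smooth. Take now $\rho=e^{\sqrt t-t}$, and let $\bar Y(x)$ be the $\mu$-mean of $Y$ in $B_\rho(x)$. Then $\bar Y\rightharpoonup Y_\infty$ in $L^2$. The pairs with $d\notin[t\rho,1/t]$ have $\gamma$-mass $o(1)$, so they are negligible by the Cauchy--Schwarz inequality. In the other pairs, replace both points by means of $\pi_\rho$ and pass to geodesic polar coordinates. The kernel $g\,d^{-3}$ changes by $o(1)d^{-3}$, apart from a further set of pairs of mass $o(1)$ at the ends of the interval. The total error is $o(1)(\int|s|^2d\gamma)^{1/2}$. If $\Theta_\sigma$ denotes the geodesic flow, we obtain
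$$\int g\cdot s\,d\gamma=\frac1t\int_{t\rho}^{1/t}\frac{d\sigma}\sigma\int_{S\Sigma}g\cdot\frac{\bar Y\circ\Theta_\sigma-\bar Y}\sigma+o(1).$$
The flow preserves the measure of $S\Sigma$. So the inner integral equals $\int\bar Y\cdot(g\circ\Theta_{-\sigma}-g)/\sigma$, which tends to $\int g\cdot\partial_eY_\infty$ uniformly in $\sigma$.
\end{proof}

\subsection{The Euler--Lagrange equations}
In this subsection $r=1$ and $t=\ell$, which is allowed by \eqref{E1}. Then $F-R=\ell\int q_iq_jH\,d\gamma$. For variations $\dot p,\dot y$, with $\sum\dot p_i=0$, let $\dot s$ be the difference quotient of $\dot y$ and put
$$\|\dot p\|_\mu^2:=\int|\dot p|^2d\mu,\qquad\|\dot y\|_*^2:=\int|\dot y|^2d\mu+\int|\dot s|^2d\gamma .$$

\begin{proposition}\label{conc}
At every point of $\cC(z)$, the Hessian of $\cG(z,a;\cdot)$ is at most $-c(\|\dot p\|_\mu^2+\ell\|\dot y\|_*^2)$. In particular, the maximizer $(p,y)$ is unique.
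\end{proposition}

\begin{proof}
The term $R$ contributes $o(\|\dot p\|^2_\mu+\|\dot y\|_*^2)$ and can be ignored.

\noindent\textbf{Step 1: the variable $p$.} Put $\theta_i:=\dot p_i/p_i$, so that $\sum p_i\theta_i=0$. Since $K\ge c$, the second derivative in $p$ is
$$-\frac{\ep^4}4\sum_{i\ne j}q_iq_jK(\xi_i,\xi_j)(\theta_i-\theta_j)^2\le-c\ep^4\sum_{i,j}p_ip_j(\theta_i-\theta_j)^2\le-c\|\dot p\|^2_\mu .$$

\noindent\textbf{Step 2: the variable $y$.} Each term of $\fq-|s|^2$ contains a factor $y$. Thus, for a sequence bounded in $\|\cdot\|_*$, Proposition \ref{comp} and \eqref{avg} give along a subsequence
\begin{equation}\label{lsc}
\liminf\int\fq\,d\gamma\ge\pi Q(Y_\infty),\qquad\Pi(z,Y)\to\Pi Y_\infty .
\end{equation}
We claim that $\mathcal Q(\dot y):=\int\fq(\dot y,\dot s)\,d\gamma+\pi\Lambda|\Pi(z,\dot y)|^2\ge c\|\dot y\|_*^2$. Otherwise there is a sequence with $\|\dot y\|_*=1$ and $\mathcal Q(\dot y)\le o(1)$. By \eqref{lsc} its limit is zero. Then $\int|\dot y|^2d\mu\to0$, and so $\mathcal Q(\dot y)\to1$, a contradiction.

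Splitting the pairs at a small fixed distance, we see that
\begin{equation}\label{small}
\int d\,(|\dot y|^2+|\dot s|^2)\,d\gamma=o(1)\|\dot y\|_*^2 .
\end{equation}
By \eqref{H}, the second derivative in $y$ is therefore $-2\ell\mathcal Q(\dot y)+o(\ell)\|\dot y\|_*^2$.

\noindent\textbf{Step 3: the mixed term.} By the symmetry of $K$, it equals $2\ell\int\dot q_iq_j\,DH[\dot y,\dot s]\,d\gamma$. Here
$$q_jDH[\dot y,\dot s]=2\dot y_i\cdot A(e,e)+\cO(d+\kappa)(|\dot y_i|+|\dot s|).$$
The first term contributes at most $C(1+\sup|f|)\|\dot p\|_\mu\|\dot y\|_*$, and the term with $\kappa$ at most $C\kappa\ell\|\dot p\|_\mu\|\dot y\|_*$. For the term with $d$, use the Cauchy--Schwarz inequality, \eqref{small} and $\ell\int d\,|\dot p_i|^2d\gamma\le C\|\dot p\|_\mu^2$. By \eqref{E1} and \eqref{f}, the total is $o(\sqrt\ell)\|\dot p\|_\mu\|\dot y\|_*$. It is absorbed by Steps 1 and 2.
\end{proof}

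\begin{proposition}\label{EL}
We have $E\le C$, $|p_i-1|\le C/\ell$ and $\max|y_i|=o(\kappa)$. Moreover, $\Pi_h(z,y)=a_h$ whenever $\lambda_h<0$. There are numbers $m_{ij}=m_{ji}\ge0$, which vanish unless $|y_i-y_j|=\kappa d_{ij}$, such that
$$\cG-\sum_{i\ne j}m_{ij}\big(|y_i-y_j|^2-\kappa^2|z_i-z_j|^2\big)$$
is stationary at $(z,p,y)$, subject only to $\sum p_i=k$.
\end{proposition}

\begin{proof}
\textbf{Step 1.} Let $\Phi^q$ be defined like $\Phi$, with the mass of $z_j$ multiplied by $q_j$. Use \eqref{move} with a free point $x$. By \eqref{H} and \eqref{f}, both at $x$ and at $z_i$,
$$P=\Phi^{q'}+\cO(1+\kappa|f|+\kappa^2\ell)=\Phi^q+\cO(1+|p'-p|).$$
Here $|p'-p|$ is the Euclidean norm, and we used $\sum_j\ep^4\max(|x-z_j|,\ep)^{-4}\le C$. By Proposition \ref{conc}, the middle term of \eqref{move} is at least $c|p'-p|^2$. Absorbing the term linear in $|p'-p|$, we get $\Phi^q(z_i)\le\Phi^q(x)+C$. Since $|\nabla\Phi^q|\le C/\ep$,
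\begin{equation}\label{flat}
\max_i\Phi^q(z_i)\le\min_\Sigma\Phi^q+C .
\end{equation}
If $p_i>p_j$, we can transfer a small amount from $p_i$ to $p_j$ within $\cC(z)$. Maximality then gives
$$\frac{\Phi^q(z_j)-C}{q_j}\le\frac{\Phi^q(z_i)+C}{q_i}.$$
As $\Phi^q\ge c\ell$, \eqref{flat} implies $q_i/q_j\le1+C/\ell$. Hence $|p_i-1|\le C/\ell$ and $\Phi^q=\Phi+\cO(1)$. Now \eqref{flat} gives $E\le C$.

\noindent\textbf{Step 2.} The inequalities for $p$ are now inactive. Those for $y$ are convex, and they are strict at $y=0$. The Karush--Kuhn--Tucker theorem gives multipliers $m_{ij},m_i\ge0$, supported on active constraints, such that
$$\mathcal M:=\cG-\sum m_{ij}\big(|y_i-y_j|^2-\kappa^2|z_i-z_j|^2\big)-\sum m_i\big(|y_i|^2-\kappa^2\big)$$
is stationary in $(p,y)$. By Proposition \ref{conc}, this point is a nondegenerate local maximum.

Keep $k$ and the multipliers fixed. For $(z',a')$ near $(z,a)$ the local maximum persists, and its value $\overline W(z',a')$ is of class $C^1$. By uniqueness, the maximizers of $\cG(z',a';\cdot)$ on $\cC(z')$ are close to $(p,y)$. Since $\cG\le\mathcal M$ on $\cC(z')$, we have $W\le\overline W$, with equality at $(z,a)$. So $(z,a)$ is a local minimizer of $\overline W$ on the domain of $W$. By Proposition \ref{sep} the constraints on $z$ are inactive, and we may also move $a$ towards the origin. Thus
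\begin{equation}\label{first}
\partial_z\mathcal M=0,\qquad(\Pi(z,y)-a)\cdot a\le0 .
\end{equation}

\noindent\textbf{Step 3.} Extend $y/\kappa$ to a $1$-Lipschitz map on $\Sigma$. Along a subsequence it converges uniformly to some $Y_\infty$, and $a/\kappa\to\alpha$. Let $Y$ be any $1$-Lipschitz map with $|Y|\le1$. By \eqref{H}, \eqref{f} and Step 1,
$$\cG(z,a;p,\kappa Y(z))=F(p,z)-\ell\kappa^2\Big[\int\fq\,d\gamma+\pi\Lambda\Big|\Pi(z,Y)-\frac a\kappa\Big|^2+o(1)\Big],$$
uniformly in $Y$. Indeed, the linear term is $\cO(\kappa\log^2\ell)=o(\ell\kappa^2)$. Compare $y$ with $\kappa Y_\alpha(z)$, and use \eqref{avg} and \eqref{lsc}. We find that $Y_\infty$ minimizes $Q+\Lambda|\Pi\cdot-\alpha|^2$, so $Y_\infty=Y_\alpha$. The inequality in \eqref{first} becomes
$$\sum_{\lambda_h<0}\frac{-\lambda_h}{\Lambda+\lambda_h}\,\alpha_h^2\le0 .$$
Hence $\alpha=0$ and $Y_\infty=0$. It follows that $\max|y_i|=o(\kappa)$ and $m_i=0$. Also $|a|<a_0\kappa$, so $\partial_{a_h}\overline W=0$ whenever $\lambda_h<0$. This means that $\Pi_h(z,y)=a_h$.
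\end{proof}

\subsection{The slope constraints}
The next proof uses equilibrium in the tangential as well as in the normal directions. This is what allows us to tilt the reference plane.

\begin{proposition}\label{slope}
We have $|y_i-y_j|=o(\kappa d_{ij})$, uniformly in $i\ne j$. In particular, all $m_{ij}$ vanish.
\end{proposition}

\begin{proof}
Put $Y:=y/\kappa$. This map is $1$-Lipschitz and tends to zero uniformly. For functions on the points we write $Y_{ij}:=Y_j-Y_i$. A pair is {\em active} if $m_{ij}>0$; in that case $|Y_{ij}|=d_{ij}$.

\noindent\textbf{Step 1: the equation.} Let $L:\R^5\to\R^{n-2}$ be affine, with $|\nabla L|\le1$, and put $Z_i:=Y_i-L(z_i)$. Let
$$w_{ij}:=-\ep^4q_iq_j\,\mathsf k'(|\xi_i-\xi_j|^2)=\ep^4d_{ij}^{-4}\big(1+\cO(d_{ij}+\kappa)\big).$$
These weights are positive and comparable to $\ep^4d_{ij}^{-4}$. We claim that, for every $\varphi\in(\R^{n-2})^k$,
\begin{equation}\label{eq}
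\sum_{i\ne j}w_{ij}Z_{ij}\cdot\varphi_{ij}+\sum_{i\ne j}m_{ij}\Big[Y_{ij}\cdot\varphi_{ij}+\cO\big(\kappa d_{ij}|\varphi_{ij}|+d_{ij}^2|\varphi_i|\big)\Big]=\cO(\ell)\int|\varphi|\,d\mu .
\end{equation}

Let $\mathsf z,\mathsf y$ be the tubular coordinate functions on $\Sp^n$, and set $\Psi:=\mathsf y-\kappa L(\mathsf z)$. Then $\Psi(\xi_i)=\kappa Z_i$. In Proposition \ref{EL}, move $\xi_i$ with velocity $v_i:=\nabla(\varphi_i\cdot\Psi)(\xi_i)$. The derivative of $F-R$ is $4\sum w_{ij}(\xi_j-\xi_i)\cdot v_i$. On $T\Sigma$ we have $\nabla^2\mathsf y=-A$, so Taylor's formula gives
$$(\xi_j-\xi_i)\cdot v_i=\varphi_i\cdot\Big(\kappa Z_{ij}+\tfrac12d_{ij}^2\big(A(e,e)+\cO(d_{ij}+\kappa)\big)\Big).$$
By \eqref{f}, that derivative equals $-2\kappa\sum w_{ij}Z_{ij}\cdot\varphi_{ij}+\cO(\kappa\ell)\int|\varphi|\,d\mu$. The derivatives of $R$ and of the penalty fit in the same error.

Next, $\dot y_i=\Gamma(\xi_i)\varphi_i$ and $\dot z_i=\Gamma'(\xi_i)\varphi_i$, where $\Gamma,\Gamma'$ are bounded in $C^1$ and $\Gamma(\xi_i)=I+\cO(\kappa)$. Hence the derivative of $|y_i-y_j|^2-\kappa^2|z_i-z_j|^2$ is $2\kappa$ times the square bracket in \eqref{eq}. This proves the claim.

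\noindent\textbf{Step 2: the excess.} Since $E\le C$, \eqref{balls} gives $\mu(B_\rho(x))\ge c\rho^2$ for $x\in\Sigma$ and $C\ep\le\rho\le1$. Define
$$\mathfrak e(x,\rho)^2:=\min_L\ \rho^{-2}\int_{B_\rho(x)}|Y-L|^2d\mu,$$
where $L$ ranges over the affine functions of the orthogonal projection to $T_x\Sigma$. Let $L_{x,\rho}$ be a minimizer. For suitable constants $C_2,\rho_0$ and for $C_2\ep\le\rho\le\rho_0$, the quadratic mean of such an $L$ on $B_\rho(x)$ is comparable to $|L(x)|+\rho|\nabla L|$.

Let $r$ be the infimum of the numbers $r'\ge C_2\ep$ such that $\mathfrak e(x,\rho)\le\rho^{3/2}$ for all $x\in\Sigma$ and all $\rho\ge r'$. Since $Y\to0$ uniformly, $r\to0$. Comparing consecutive dyadic radii and summing, we obtain
\begin{equation}\label{camp}
|(L_{x,\rho}-L_{x,2r})(x)|+\rho\,|\nabla(L_{x,\rho}-L_{x,2r})|\le C\rho^{3/2}\qquad(2r\le\rho\le\rho_0).
\end{equation}
Taking $\rho$ small and fixed, we see that $L_{x,2r}(x)$ and $\nabla L_{x,2r}$ tend to zero uniformly in $x$.

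It suffices to prove that $r\le C\ep$. Indeed, each point has mass $\ep^2$, so in that case $|Y_i-L_{z_i,2r}(z_i)|\le C\ep^{3/2}$. Together with \eqref{camp} and $Y\to0$, this shows that the quadratic mean of $Y-Y_i$ on $B_\rho(z_i)$ is $o(\rho)$, uniformly in $i$ and $\rho\ge2r$. Apply this to $B_\rho(z_j)\subset B_{2\rho}(z_i)$, with $\rho=\max(d_{ij},2r)\le Cd_{ij}$. The result is $|Y_{ij}|=o(d_{ij})$.

Suppose then that $t:=\log(r/\ep)\to\infty$ along a subsequence. By the definition of $r$, there is $x\in\Sigma$ with
\begin{equation}\label{nontriv}
\mathfrak e(x,2r)\ge cr^{3/2}.
\end{equation}
Take $L=L_{x,2r}$ in Step 1, and put $\rho_i:=r+|z_i-x|$. By \eqref{camp},
\begin{equation}\label{growth}
\int_{B_\rho(x)}|Z|^2d\mu\le C\rho^5\qquad\hbox{for all }\rho\ge r.
\end{equation}
We also have $|Z_i|=o(\rho_i)$, uniformly in $i$. To see this, suppose that $|Z_i|\ge\theta\rho_i$ for a fixed small $\theta$. Since $Z$ is $2$-Lipschitz, \eqref{growth} gives $c\theta^4\rho_i^4\le C\rho_i^5$. Then $\rho_i\ge c\theta^4$, which contradicts $Z\to0$. For an active pair, $Z_{ij}=Y_{ij}+o(d_{ij})$ has length $(1+o(1))d_{ij}$. Hence $d_{ij}=o(\rho_i)$ for active pairs.

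\noindent\textbf{Step 3: an energy estimate.} Use \eqref{eq} with $\varphi=\eta^2Z$, where $\eta_i:=(r/\rho_i)^2$. For an active pair, the last observations give $\varphi_{ij}=\eta_i^2(Y_{ij}+o(d_{ij}))$. So the square bracket in \eqref{eq} is at least $\frac12\eta_i^2d_{ij}^2$. Summing \eqref{growth} over dyadic annuli bounds the right-hand side of \eqref{eq} by $C\ell r^{7/2}$. Note that
\begin{equation}\label{logs}
\ell r^{1/2}=(t+|\log r|)\,r^{1/2}=o(t).
\end{equation}

For the first sum in \eqref{eq} we use the identity $Z_{ij}\cdot\varphi_{ij}=|(\eta Z)_{ij}|^2-\eta_{ij}^2Z_i\cdot Z_j$. We must bound $\sum w_{ij}\eta_{ij}^2|Z_i||Z_j|$, and we may assume $\rho_i\le\rho_j$. If $d_{ij}\le\rho_i/2$, then $|\eta_{ij}|\le C\eta_id_{ij}/\rho_i$. These pairs contribute at most
$$C\ep^2\sum_i\eta_i^2\rho_i^{-2}|Z_i|^2\log(\rho_i/\ep)\le Ctr^3 .$$
For the other pairs $d_{ij}\ge c\rho_j$, and they contribute at most
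$$C\Big(\ep^2\sum_i\eta_i^2|Z_i|\Big)\Big(\ep^2\sum_j\rho_j^{-4}|Z_j|\Big)\le Cr^{7/2}r^{-1/2}.$$
We conclude that
\begin{equation}\label{cacc}
\sum w_{ij}|(\eta Z)_{ij}|^2+\sum m_{ij}\eta_i^2d_{ij}^2\le Ctr^3 .
\end{equation}

\noindent\textbf{Step 4: blow-up.} Rescale by $r$ around $x$. By \eqref{growth} and \eqref{cacc}, Proposition \ref{comp} applies to $Z/r^{3/2}$. It gives a limit $Z_\infty\in H^1_{loc}(\R^2)$ with $\int_{B_\rho}|Z_\infty|^2\le C\rho^5$ for $\rho\ge1$.

Use \eqref{eq} with $\varphi_i=\chi((z_i-x)/r)$, where $\chi\in C_c^\infty(\R^5,\R^{n-2})$, and divide by $tr^{3/2}$. The terms with $m_{ij}$ are $\cO(r^{1/2})$ by \eqref{cacc}. The right-hand side is $o(1)$ by \eqref{logs}. In the first sum, the pairs with $d_{ij}\ge3r$ contribute $\cO(1/t)$ by \eqref{growth}. By Proposition \ref{comp}, the remaining terms converge to
$$\int_{S\R^2}\partial_eZ_\infty\cdot\partial_e\chi=\pi\int_{\R^2}\nabla Z_\infty\cdot\nabla\chi .$$
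So $Z_\infty$ is harmonic. Its growth is subquadratic, hence it is affine. The first limit in Proposition \ref{comp} now gives $\mathfrak e(x,2r)=o(r^{3/2})$, which contradicts \eqref{nontriv}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
By Propositions \ref{EL} and \ref{slope}, $(p,\xi)$ is a critical point of
$$F-\pi\Lambda\ell\sum_{\lambda_h=0}\Pi_h(z,y)^2$$
among configurations in $\Sp^n$. Put $c_h:=\Pi_h(z,y)$ for $\lambda_h=0$. By nondegeneracy, the Jacobi field $\sum c_h\omega_h$ is the normal part of a Killing field of size $\cO(|c|)$. Move all the $\xi_i$ along this field. The function $F$ does not change. Since $\mu$ tends to the area measure, the derivative of $\Pi_h(z,y)$ is $c_h+o(|c|)$. Hence $c=0$, and $(p,\xi)$ is critical for $F$ among configurations in $\Sp^n$. If $n=3$, the derivatives normal to $\Sp^3$ vanish as well, because $F$ is invariant under the reflection in $\Sp^3$.

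Proposition \ref{red} now provides the solution, and $\delta_i/\delta_j=q_i/q_j\to1$. By \eqref{H}, \eqref{f} and Propositions \ref{equi} and \ref{EL},
$$F(p,\xi)=\int\Phi\,d\mu+\cO(1)=2\pi\ell|\Sigma|+\cO(1).$$
This gives the formula for $\log(1/\delta_i)$, and with it the bound on the remainders. Property \eqref{2D} follows from Proposition \ref{sep} and \eqref{balls}. The limit of $v_k^4/k$ follows from \eqref{balls} and $\int U_i^4=32\pi^2/3$.
\end{proof}

\section{The necessity of minimality}\label{sec4}

\begin{proof}[Proof of Theorem \ref{thm2}]
\textbf{Step 1: the balance of forces.} We first bring the solutions into the setting of Section \ref{sec2}. Let the conformal group act on $u$. The moment $\int xu$ is then a smooth function on the group, because the action can be transferred to the test functions $x_j$. Near the identity, this function is exponentially close in $C^2$ to the one for $u=\sqrt2$, which vanishes at the identity and has surjective differential there. So a conformal map exponentially close to the identity achieves $\int xu=0$. It sends bubbles to bubbles.

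Next we solve the equations $\langle v-V,Z_{il}\rangle=0$ for the parameters, using as variables $\log\delta_i$ and the displacements of $\xi_i$ in units of $\delta_i$. The initial defect is exponentially small. The Jacobian is exponentially close to minus the Gram matrix of the $Z_{il}$, and the second derivatives are at most $k^C$. The inverse function theorem gives a solution at exponentially small distance.

These changes preserve the hypotheses and the set $S$. By the uniqueness in Proposition \ref{corr}, the new parameters form a critical point of $\tilde J$. With $q_i:=\delta_i/\delta\in[c,1]$, Proposition \ref{exp} gives
\begin{equation}\label{bal}
\nabla_\xi\sum_{i\ne j}q_iq_jK(\xi_i,\xi_j)=\cO(e^{-ck}).
\end{equation}

\noindent\textbf{Step 2: the stress tensor.} In this section let $\ep:=k^{-1/2}$, $\ell:=\log(1/\ep)$, $d_{ij}:=|\xi_j-\xi_i|$ and $e_{ij}:=(\xi_j-\xi_i)/d_{ij}$. Consider the measures
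$$\gamma_k:=\frac{\ep^4}\ell\sum_{i\ne j}\frac{q_iq_j}{d_{ij}^2}\,\delta_{(\xi_i,e_{ij})}.$$
By \eqref{2D}, $\ep^2\sum_{j\ne i}d_{ij}^{-2}$ is comparable to $\ell$, while $\ep^2\sum_{j\ne i}(d_{ij}^{-1}+\ep^2d_{ij}^{-4})\le C$. Along a subsequence, $\gamma_k$ therefore converges to a measure $\gamma_x(de)\,\sigma(dx)$ on the unit tangent bundle of $\Sp^4$. Here the $\gamma_x$ are probability measures, $\sigma$ has support $S$, and
\begin{equation}\label{ahl}
cr^2\le\sigma(B_r(x))\le Cr^2\qquad(x\in S,\ r\le1).
\end{equation}
Put $T(x):=2\int e\otimes e\,\gamma_x(de)$. This is a nonnegative symmetric operator on $T_x\Sp^4$, with trace $2$. Let $X$ be a smooth vector field on $\Sp^4$. By \eqref{green}, the derivative of $K(\xi_i,\xi_j)$ along its flow is $-2d_{ij}^{-2}(e_{ij}\cdot\nabla_{e_{ij}}X+\cO(d_{ij}))$. So \eqref{bal} yields
\begin{equation}\label{stat}
\int T:\nabla X\,d\sigma=0 .
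\end{equation}

\noindent\textbf{Step 3: $T\le I$.} Fix a unit vector $\omega\in\R^5$. The kernel
$$N(x):=\frac1{|x|^2+\ep^2}-\frac{2(x\cdot\omega)^2}{(|x|^2+\ep^2)^2}=-\frac12\int_0^\infty\partial_\omega^2\,e^{-\lambda(|x|^2+\ep^2)}\,\frac{d\lambda}\lambda$$
is positive semidefinite, because $-\partial^2_\omega e^{-\lambda|x|^2}$ has a nonnegative Fourier transform. For smooth $\chi$, the bounds of Step 2 give
$$0\le\ep^4\sum_{i,j}q_iq_j\,\chi(\xi_i)\chi(\xi_j)\,N(\xi_j-\xi_i)=\ell\int\chi^2\big(1-2(e\cdot\omega)^2\big)\,d\gamma_k+\cO(1).$$
Dividing by $\ell$ and passing to the limit, we find $T\le I$ at $\sigma$-almost every point.

\noindent\textbf{Step 4: conclusion.} The symmetric operators with $0\le T\le I$ and trace $2$ form the convex hull of the orthogonal projections on $2$-planes. Choose measurably, for each $x$, a probability measure on the $2$-planes of $T_x\Sp^4$ with barycentre $T(x)$. This defines a $2$-varifold with weight $\sigma$. It is stationary by \eqref{stat}, and its density is bounded below by \eqref{ahl}. By Allard's rectifiability and regularity theorems \cite{Al}, a stationary varifold with a positive lower density bound is rectifiable, and an open dense subset of its support is a smooth minimal submanifold.
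\end{proof}

\end{document}
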